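\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\tP}{\tilde\Phi}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HS}{\mathrm{HS}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Id}{Id}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Extensive shear-induced chaos in networks of stochastically perturbed Hopf systems}
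\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that shear-induced chaos is extensive. For $N$ noisy Hopf oscillators, coupled linearly along any graph of bounded degree, large shear makes an asymptotically one-half fraction of the $2N$ Lyapunov exponents positive, and we determine the entropy per oscillator to leading order. All thresholds are independent of $N$. We also show that, whenever a single oscillator is chaotic, its Lyapunov spectrum is stable under weak coupling, uniformly in $N$. The proofs rest on a finite-time lower bound for the sum of the first $N$ exponents, which we obtain by deforming the trajectories into the complex domain.
\end{abstract}

\section{Introduction}

Two solutions of a stochastic differential equation which feel the same noise may approach each other or separate. In the theory of random dynamical systems \cite{Arn98}, this is measured by the \emph{Lyapunov exponents}. A negative top exponent is associated with synchronization, and a positive one with chaos. One of the simplest ways in which noise creates chaos is through \emph{shear}: if the frequency of an oscillator depends on its amplitude, small random displacements are stretched and folded \cite{LY08}.

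For the Hopf normal form with additive noise, it was conjectured in \cite{DNR11,DELR18} that large shear makes the top exponent positive. Breden and Engel \cite{BE} gave a computer-assisted proof of positivity for a conditioned exponent on an annulus. Chemnitz and Engel \cite{CE} obtained positivity on the whole plane in a limit of large shear and small noise. Baxendale \cite{Bax} then proved the conjecture, showing that the exponent grows like the power $2/3$ of the shear. Breden, Chu, Lamb and Rasmussen \cite{BCLR} enclosed the exponent across the transition.

These results concern one oscillator. Several of the systems behind the conjecture, such as laser arrays \cite{BDEW14}, consist of many. For such systems one wants to know how much chaos there is. Following Ruelle \cite{Rue82}, one expects the number of positive exponents and their sum to be proportional to the size of the system. This property, called \emph{extensive chaos}, is routinely observed numerically (see e.g.\ \cite{KGO}). It is understood for weakly coupled maps with uniform expansion or hyperbolicity, starting with \cite{BS88}, but much less is known when the hyperbolicity is non-uniform. The method of \cite{BBPS22} gives a positive top exponent for certain stochastic equations of large but fixed dimension. The closest result we know is due to Blumenthal, Xue and Yang \cite{BXY}, who estimate all exponents of $N$ coupled standard maps under noise which is non-degenerate on the Grassmannian bundle. Their parameter has to be large in terms of $N$, and they single out the limit $N\to\infty$ as a problem of interest.

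In this work we prove extensive chaos for networks of Hopf oscillators with additive white noise.

\subsection{The random dynamical system}

We consider the equation on $\C^N$
\begin{equation}\label{sde}
\rmd u_j=f_j(u)\,\rmd t+\sigma\,\rmd W_j,\qquad
f_j(u)=\mu_ju_j-g|u_j|^2u_j+\sum_{k=1}^NK_{jk}u_k ,
\end{equation}
where $g=a-\rmi b$, $\mu_j=\alpha_j+\rmi\beta_j$ and $a,\sigma>0$. The real and imaginary parts of the $W_j$ are independent standard Brownian motions, and $b$ is the shear. For $N=1$ this is the equation of \cite{BE}.

A \emph{network} in the class $\mathcal N(\Delta,\kappa,\mu_*)$ consists of a graph on $\{1,\dots,N\}$ with degrees at most $\Delta$, numbers $|\mu_j|\le\mu_*$, and a complex matrix $K$ with $|K_{jk}|\le\kappa$ which vanishes unless $j$ and $k$ are distinct neighbours. The size $N$ is arbitrary, and no symmetry or sign condition is placed on $K$. In particular, \eqref{sde} includes the stochastic discrete complex Ginzburg--Landau equation on every box or torus of the lattice $\mathbb Z^d$, with the diagonal of the Laplacian absorbed into $\mu_j$.

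The drift is smooth and dissipative and the noise is non-degenerate. Hence \eqref{sde} generates a random dynamical system with a unique stationary measure. We denote its Lyapunov exponents by $\Lambda_1\ge\dots\ge\Lambda_{2N}$ and put
\[
\Sigma_k=\Lambda_1+\dots+\Lambda_k,\qquad H=\sum_i\max(\Lambda_i,0).
\]
By Pesin's formula for random systems, $H$ is the metric entropy (see \cite{LedY88,Bis14}, and \cite{LZ} for a setting which covers \eqref{sde}). We use this only as an interpretation. The many-body version of the conjecture of \cite{DELR18} is the following.

\begin{question}\label{question}
Is there a shear strength, independent of $N$, beyond which $H$ and the number of positive exponents are of order $N$?
\end{question}

\subsection{The main results}

Let $\nu_\alpha$ be the stationary law of the amplitude of a single oscillator,
\[
\nu_\alpha(\rmd r)\propto r\exp\Big(\frac{2\alpha r^2-ar^4}{2\sigma^2}\Big)\rmd r ,
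\]
and let $\gamma_0$ be the top exponent of the nilpotent equation
\begin{equation}\label{nilpotent}
\rmd X=Y\,\rmd B,\qquad \rmd Y=X\,\rmd t .
\end{equation}
By \cite{AX90}, $\gamma_0=\pi/(2^{1/3}3^{1/6}\Gamma(1/3)^2)\approx0.29$. Our first result answers Question~\ref{question} for couplings of any fixed strength.

\begin{theorem}\label{thm:shear}
Fix $a,\sigma,\kappa,\mu_*>0$ and $\Delta\ge1$. For every $\delta\in(0,1)$ there are $c>0$ and $b_0$ such that the following holds for all $b\ge b_0$ and all networks in $\mathcal N(\Delta,\kappa,\mu_*)$.
\begin{enumerate}
\item[(i)] $\Lambda_i\ge c\,b^{2/3}$ for $i\le(1-\delta)N+1$, and $\Lambda_i\le-c\,b^{2/3}$ for $i\ge(1+\delta)N$.
\item[(ii)] The entropy satisfies
\[
\bigg|\frac{H}{Nb^{2/3}}-\frac{\gamma_0(2\sigma)^{2/3}}{N}\sum_{j=1}^N\int r^{2/3}\,\nu_{\alpha_j}(\rmd r)\bigg|\le\delta .
\]
\end{enumerate}
\end{theorem}

For $N=1$, part (ii) is Baxendale's asymptotic formula \cite[Theorem 3.1]{Bax}. For $N\le1/\delta$, part (i) says that exactly $N$ exponents are positive. We will also see that $|\Sigma_{2N}|\le CN$ uniformly in $b$. Together with (i), this shows that the Lyapunov dimension is at least $2N(1-Cb^{-2/3})$.

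Our second result does not require large shear.

\begin{theorem}\label{thm:weak}
Fix $a,\sigma>0$, $b\in\R$, $\mu\in\C$ and $\Delta\ge1$, and let $\Lambda_1^0\ge\Lambda_2^0$ be the exponents of a single oscillator with these parameters. For every $\delta>0$ there is $\kappa>0$ such that every network with degrees at most $\Delta$, $|K_{jk}|\le\kappa$ and $|\mu_j-\mu|\le\kappa$ satisfies
\[
\big|H/N-\max(\Lambda_1^0,0)\big|\le\delta .
\]
If $\Lambda_1^0>0$, then also
\[
\frac1N\sum_{i\le N}|\Lambda_i-\Lambda_1^0|+\frac1N\sum_{i>N}|\Lambda_i-\Lambda_2^0|\le\delta .
\]
\end{theorem}

Thus any proof of chaos for one oscillator yields extensive chaos for weakly coupled networks. For instance, by \cite{BCLR} this applies to $a=\Re\mu=4$, $\sigma=\sqrt2$ and every $b\in[21.5381,30]$.

\begin{remark}
We do not treat graphs of unbounded degree or the continuum Ginzburg--Landau equation. We also do not prove that $H/N$ converges as $N\to\infty$ at fixed parameters.
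\end{remark}

The difficulty in both theorems is that volume growth cannot be bounded below one subspace at a time. In the uncoupled network, the space spanned by both tangent directions at half of the sites is invariant, has dimension $N$, and does not expand. A small coupling might bring the relevant subspace close to such spaces. Moreover, in a large network there are always sites at which hyperbolicity fails. There is no invariant cone field to rely on, and the dissipation destroys the symplectic structure.

We proceed differently. We write the law of the trajectory as a mixture of uniform measures on tori, whose angles describe tiny bumps placed at suitable sites and times. An $N\times N$ minor of the linearized flow extends holomorphically in these angles. Far from the real torus, the bumps act as strong nilpotent kicks which restore uniform hyperbolicity, so that the minor can be computed. Convexity then brings the estimate back to the real torus, at a logarithmic cost per bump.

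The use of subharmonicity to bound Lyapunov exponents is due to Herman \cite{Her83}, and the convexity argument to Sorets and Spencer \cite{SS91}; see also \cite{DK}. Our auxiliary variables are in the spirit of \cite{ES88}. The analysis of a single site uses the scaling of Pinsky and Wihstutz \cite{PW88} and the adjoint method of \cite{APW86}, as does \cite{Bax}. To our knowledge, the adaptive decomposition of a path measure into tori, and the resulting bound with no loss in the dimension, are new.

The paper is organized as follows. Section~\ref{sec:var} introduces the variational equation and the local quantities we use. Section~\ref{sec:finite} contains the finite-time bounds. We apply them to large shear in Section~\ref{sec:shear} and to weak coupling in Section~\ref{sec:weak}. The appendices contain estimates on the stationary measure and an elementary geometric lemma.

\section{Variational equation and local Green's functions}\label{sec:var}

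Throughout, $u$ is the stationary solution of \eqref{sde}. We write $j\sim k$ for neighbours, and $j\simeq k$ if $j\sim k$ or $j=k$. Unless stated otherwise, constants $C,c>0$ depend only on $a,\sigma,\Delta,\mu_*$ and an upper bound for $\kappa$. They never depend on $N$ or on the network. The following two lemmas are proved in Appendix~\ref{app:stat}.

\begin{lemma}\label{lem:moments}
For all $\theta,x>0$, and uniformly in $b$,
\[
\E\exp\Big(\theta\sup_{0\le t\le1}|u_j(t)|^2\Big)\le C_\theta,\qquad \P(|u_j(0)|\le x)\le Cx .
\]
\end{lemma}

\begin{lemma}\label{lem:amplitude}
Along any sequence of networks and sites $j$ with $\alpha_j\to\alpha$ and either $b\to\infty$ or $\kappa\to0$, the law of $|u_j(0)|$ converges to $\nu_\alpha$.
\end{lemma}

We identify a tangent vector $v\in\C$ with $y=(y^1,y^2)=(v,\bar v)/\sqrt2$ and complexify. This changes neither norms nor singular values. The variational equation becomes
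\begin{equation}\label{var}
\dot y_j=A_j(u_j,\bar u_j)y_j+(\bK y)_j,\qquad
A_j(u,\tilde u)=\begin{pmatrix}\mu_j-2gu\tilde u&-gu^2\\-\bar g\tilde u^2&\bar\mu_j-2\bar gu\tilde u\end{pmatrix},
\end{equation}
where $(\bK y)_j=\sum_k\operatorname{diag}(K_{jk},\bar K_{jk})y_k$ and $\|\bK\|\le\Delta\kappa$. Let $\Phi(t,s)$ be its propagator from time $s$ to time $t$. By subadditivity,
\begin{equation}\label{kingman}
\Sigma_k=\lim_{T\to\infty}\frac1T\E\log\|\wedge^k\Phi(T,0)\|=\inf_{T>0}\frac1T\E\log\|\wedge^k\Phi(T,0)\| ,
\end{equation}
and Liouville's formula gives
\begin{equation}\label{trace}
\Sigma_{2N}=\sum_j\E\big(2\alpha_j-4a|u_j|^2\big)=O(N).
\end{equation}

The \emph{local propagator} $\Phi_j(t,s)$ is that of $\dot y=A_j(u_j,\bar u_j)y$. Here $u_j$ is still the trajectory of the coupled system. It has the form
\begin{equation}\label{su11}
\Phi_j(t,s)=\begin{pmatrix}p&q\\\bar q&\bar p\end{pmatrix},\qquad
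|p|^2-|q|^2=\exp\int_s^t(2\alpha_j-4a|u_j|^2)>0,
\end{equation}
so that $|q|<|p|$ and $\|\Phi_j(t,s)\|\le2|p|$. For an interval $I=[t_0,t_1]$, let $p_I$ be the upper left entry of $\Phi_j(t_1,t_0)$. Since $p_I\neq0$, the local equation with boundary conditions $y^2(t_0)=y^1(t_1)=0$ has a Green's function. For $t_0\le s<t\le t_1$ it is given by
\[
G_I(s,t)=-\frac{\Phi_j(s,t_0)e_1e_1^{T}\Phi_j(t_1,t)}{p_I},\qquad
G_I(t,s)=\frac{\Phi_j(t,t_1)e_2e_2^{T}\Phi_j(t_0,s)}{p_I/\det\Phi_j(t_1,t_0)} .
\]
We put
\[
D_I=\sup_{s\ne t}\|G_I(t,s)\|,\qquad \hat D_I=\max\Big(D_I,\,1+\sup_I|u_j|\Big).
\]
Using $\|M^{-1}\|=\|M\|/|\det M|$ for $2\times2$ matrices, we find
\begin{equation}\label{Dbound}
D_I\le2\sup_{t_0\le s\le t\le t_1}\frac{\|\Phi_j(t_1,t)\|\,\|\Phi_j(s,t_0)\|\max(1,\det\Phi_j(t,s))}{\|\Phi_j(t_1,t_0)\|}\le2\exp\Big(4\int_I\|A_j\|\Big).
\end{equation}
If $y$ solves the local equation on $I$, except for a jump $h\in\C^2$ at one time, then the representation of $y$ by $G_I$ gives
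\begin{equation}\label{apriori}
\sup_I|y|\le D_I\big(|h|+|y^2(t_0)|+|y^1(t_1)|\big).
\end{equation}
Finally, for two continuous paths $u_j$ and $u_j'$ the resolvent identity gives
\begin{equation}\label{lip}
\bigg|\frac1{D_I(u_j)}-\frac1{D_I(u_j')}\bigg|\le\int_I\|A_j(u_j,\bar u_j)-A_j(u_j',\bar u_j')\|\,\rmd t .
\end{equation}

\section{Finite-time bounds for sums of exponents}\label{sec:finite}

This section bounds $\Sigma_k$ in terms of the local propagators on one finite time interval. We state the lower bound in Section~\ref{sec:statement}. Its proof consists of the construction of the tori (Section~\ref{sec:tori}), the complex deformation at one site (Section~\ref{sec:deform}), and the return to the coupled real system (Section~\ref{sec:return}). Section~\ref{sec:upper} gives a matching upper bound, which is much easier.

\subsection{The lower bound}\label{sec:statement}

Fix $0<\tau\le\Theta$. Let $M_j$ be the smallest power of two such that, when $[0,\tau]$ is cut into $M_j$ equal intervals $I$, each of them satisfies $|I|\hat D_I\le\Theta$ at site $j$. It is finite by \eqref{Dbound}. Put
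\[
B=(2+|b|)(\tau+\tau^{-1})\,\Theta/\tau\ \ge4 .
\]

\begin{proposition}\label{prop:lower}
There is an absolute constant $\eta_0>0$ such that, if $\Delta\kappa\Theta\le\eta_0$, then
\[
\Sigma_N\ge\frac1\tau\sum_{j=1}^N\E\Big[\log\|\Phi_j(\tau,0)\|-CM_j\log(BM_j)\Big].
\]
The constant $C$ does not depend on $b$, $\tau$ or $\Theta$.
\end{proposition}

We may assume that the right-hand side is finite. We fix a multiple $T$ of $\tau$ and work on $[0,T]$.

\subsection{Decomposition of the path measure into tori}\label{sec:tori}

A \emph{cell} $\cc$ is a site $j$ together with a time interval $[n\tau,(n+1)\tau]\subset[0,T]$. We write $\cc\simeq\cc'$ if the time intervals agree and $j\simeq j'$. The intervals \emph{of level $m$} in a cell are its $2^m$ equal subintervals. Put
\[
\psi_{\cc,m}=\min_{I\text{ of level }m}\frac{\Theta}{|I|\hat D_I},
\]
and let $M_\cc$ be the least $2^m$ with $\psi_{\cc,m}\ge1$. It has the law of $M_j$.

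Take independent variables $U_\cc$, uniform on $(\frac12,1)$ and independent of $u$. The \emph{level} $m_\cc$ of the cell is the least $m$ with $\psi_{\cc,m}>U_\cc$, so that $2^{m_\cc}\le M_\cc$. We call the intervals of level $m_\cc$ \emph{selected}. With $L_m=2^mB$, a selected interval of level $m$ satisfies
\begin{equation}\label{selected}
|I|\hat D_I\le2\Theta,\qquad \max\big(\hat D_I,\,|I|^{-1},\,\tau,\,|b|\big)\le L_m .
\end{equation}

The first and last subintervals of length
\[
\ell_m=c_0L_m^{-12}
\]
of a selected interval are its \emph{left and right slots}. The small constant $c_0$ depends only on $a$ and $\mu_*$ and is fixed in Section~\ref{sec:deform}. For a slot $i$ at site $j$, let $\chi_i$ be the tent function of height one on the slot. Let $\zeta_i$ be the value of $u_j$ at the midpoint, minus the average of its values at the endpoints. For a vector $\xi=(\xi_i)$, let $h(\xi)$ be the path whose $j$-th component is $\sum_{i\text{ at }j}\xi_i\chi_i$. We write
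\[
u=u^*+h(\zeta).
\]

\begin{lemma}\label{lem:tori}
On an extension of the probability space there are centres $\zeta_i^0\in\C$, radii $\rho_i\in(0,1]$ and a $\sigma$-algebra $\mathcal T$ with the following properties. The levels, $u^*$, the centres and the radii are $\mathcal T$-measurable. Given $\mathcal T$, the variables $(\zeta_i-\zeta_i^0)/\rho_i$ are independent and uniform on the unit circle. Moreover,
\begin{equation}\label{radii}
\E\sum_i\log\frac1{\rho_i}\le C\sum_\cc\E\big[M_\cc\log(BM_\cc)\big].
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: the conditional density.} First fix a deterministic family $\mathbf m$ of levels, and with it the slots. For the process $u(0)+\sigma W$, the $\zeta_i$ are independent Gaussian variables, independent of $u^*$. By Girsanov's theorem, the law of $\zeta$ given $u^*$ for the solution of \eqref{sde} therefore has density proportional to $\exp(-\sum_\cc\mathcal E_\cc)$, where
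\[
\mathcal E_\cc=\sum_{i\text{ in }\cc}\frac{2|\zeta_i|^2}{\sigma^2\ell_{\mathbf m_\cc}}-\frac1{\sigma^2}\Big(\Re\int\overline{f_j(u)}\,\rmd u_j-\frac12\int|f_j(u)|^2\,\rmd t\Big)
\]
and the integrals are over the time interval of $\cc$. Writing $h=h(\xi)$ and expanding, we get
\begin{equation}\label{shift}
\mathcal E_\cc(u+h)-\mathcal E_\cc(u)=\Re\int\bar\vartheta\,\rmd W_j+\frac12\int|\vartheta|^2\rmd t,\qquad
\sigma\vartheta=\dot h_j-f_j(u+h)+f_j(u).
\end{equation}
This is a polynomial in $\xi,\bar\xi$ of degree at most six, without constant term. It involves only the slots in cells $\cc'\simeq\cc$. By Fubini's theorem we may therefore choose, for almost every $u^*$, a version of $\mathcal E_\cc$ which is a polynomial in the corresponding $\zeta_i,\bar\zeta_i$.

Let $Z_\cc(\mathbf m)$ be the sum of the absolute values of the coefficients in \eqref{shift}, and let $L=\max_{\cc'\simeq\cc}L_{\mathbf m_{\cc'}}$. The number of coefficients is polynomial in $L$. So is the first moment of each of them, by It\^o's isometry and Lemma~\ref{lem:moments}. Hence $\E Z_\cc(\mathbf m)\le L^{C'}$ for a constant $C'$. Let $Z_\cc^*$ be the sum of $L^{-C'-1}Z_\cc(\mathbf m)$ over all choices of $(\mathbf m_{\cc'})_{\cc'\simeq\cc}$. Then
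\begin{equation}\label{Zstar}
\E Z_\cc^*\le C,\qquad Z_\cc(\mathbf m)\le L^{C'+1}Z_\cc^*\quad\text{for all }\mathbf m .
\end{equation}

\emph{Step 2: making the density flat.} Let $E_\cc$ be standard exponential variables, independent of each other and of $(u,U)$. Restrict to the event that the levels equal $\mathbf m$, and condition on $u^*$, on $U$ and on the numbers $\mathcal E_\cc^*=\mathcal E_\cc+E_\cc$. Since
\[
e^{-\mathcal E_\cc}\,e^{-(\mathcal E_\cc^*-\mathcal E_\cc)}\mathbf 1_{\{\mathcal E_\cc<\mathcal E_\cc^*\}}=e^{-\mathcal E_\cc^*}\mathbf 1_{\{\mathcal E_\cc<\mathcal E_\cc^*\}},
\]
the vector $\zeta$ is then uniformly distributed on $\bigcap_\cc\Omega_\cc$, where
\[
\Omega_\cc=\{\zeta:\ \mathcal E_\cc<\mathcal E_\cc^*,\text{ and the path }u^*+h(\zeta)\text{ has level }\mathbf m_\cc\text{ in }\cc\}.
\]
The set $\Omega_\cc$ constrains only the slots in cells $\cc'\simeq\cc$.

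We estimate how far $\zeta$ is from the complement of $\Omega_\cc$. Put
\[
\delta_\cc=\min_{2^m\le M_\cc}|\psi_{\cc,m}-U_\cc| .
\]
Then $\P(\delta_\cc<x\mid u)\le4xM_\cc$, so $\E(M_\cc\delta_\cc)^{-1/2}\le C$. By \eqref{lip} and \eqref{selected}, adding $h(\xi)$ with $|\xi|_\infty\le1$ changes each $\psi_{\cc,m}$, $m\le m_\cc$, by at most $CL^4|\xi|_\infty$. It changes $\mathcal E_\cc$ by at most $Z_\cc(\mathbf m)|\xi|_\infty$. Consequently
\begin{equation}\label{slack}
\zeta+\xi\in\Omega_\cc\quad\text{whenever}\quad|\xi|_\infty\le c\min\big(1,\ E_\cc/Z_\cc(\mathbf m),\ \delta_\cc L^{-4}\big).
\end{equation}

\emph{Step 3: boxes.} Consider dyadic cubes in the coordinates of the slots in the cells $\cc'\simeq\cc$. Let $n_\cc\ge0$ be the least integer such that the cube of side $2^{-n_\cc}$ containing $\zeta$ lies in $\Omega_\cc$. By \eqref{Zstar} and \eqref{slack},
\[
n_\cc\le C\log(BY_\cc),\qquad Y_\cc=Z_\cc^*+E_\cc^{-1/2}+(M_\cc\delta_\cc)^{-1/2}+\sum_{\cc'\simeq\cc}M_{\cc'} ,
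\]
and $\E Y_\cc\le C\sum_{\cc'\simeq\cc}\E M_{\cc'}$.

For a slot $i$ in $\cc$, put $n(i)=\max_{\cc'\simeq\cc}n_{\cc'}$, and let $Q_i\subset\C$ be the dyadic square of side $2^{-n(i)}$ containing $\zeta_i$. The box $\prod_iQ_i$ lies in every $\Omega_\cc$, and every $n_\cc$ is constant on it. These boxes therefore partition $\bigcap\Omega_\cc$ up to a null set. Given the box, the $\zeta_i$ are independent and uniform on the $Q_i$.

\emph{Step 4: circles.} Apply Lemma~\ref{lem:square} in each $Q_i$, and let $\mathcal T$ be generated by everything we have conditioned on. The conditional expectation of $\log(1/\rho_i)$ given the box is at most $n(i)\log2+C$. A cell has at most $2M_\cc$ slots. Using $x\log y\le x\log x+y$, we obtain
\[
\E\sum_i\log\frac1{\rho_i}\le C\sum_\cc\sum_{\cc'\simeq\cc}\E\big[M_\cc\log(BY_{\cc'})\big]\le C\sum_\cc\E\big[M_\cc\log(BM_\cc)\big].\qedhere
\]
\end{proof}

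\subsection{Complex deformation at a single site}\label{sec:deform}

The next argument is deterministic. We fix the data in $\mathcal T$ and the path $u$, and attach a variable $z_i\in\C\setminus\{0\}$ to every slot. In a left slot we replace the pair $(u_j,\bar u_j)$ in \eqref{var} by
\[
\big(u_j^*+(\zeta_i^0+\rho_iz_i)\chi_i,\ \ \bar u_j^*+(\bar\zeta_i^0+\rho_iz_i^{-1})\chi_i\big).
\]
In a right slot we do the same with $z_i$ and $z_i^{-1}$ interchanged. When all $|z_i|=1$, this gives the variational equation along the real paths of the torus of Lemma~\ref{lem:tori}. Let $\Psi_j(t,s)$ be the deformed local propagator. It is holomorphic in $z$.

For a selected interval $I$ of level $m$, with left slot $i$ and right slot $i'$, put
\[
s_I^-=-\tfrac13g\ell_m\rho_i^2z_i^2,\qquad s_I^+=-\tfrac13\bar g\ell_m\rho_{i'}^2z_{i'}^2,\qquad S_I=C_1L_m ,
\]
where $C_1\ge200$ is a large absolute constant. We work on the product of annuli
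\[
\mathcal A=\{z:\ S_I<|s_I^\pm|<2S_I\text{ for all selected }I\}.
\]
Let $n_j$ be the number of selected intervals at site $j$.

\begin{lemma}\label{lem:site}
If $c_0$ is small enough, the following holds for all $z\in\mathcal A$ and all $j$.
\begin{enumerate}
\item[(a)] The lower right entry of $\Psi_j(T,0)$ equals $\prod_Ip_Is_I^-s_I^+(1+\epsilon_I(z))$. Here the product is over the selected intervals at site $j$, and the $\epsilon_I$ are holomorphic with $|\epsilon_I|\le\frac12$.
\item[(b)] The deformed local equation on $[0,T]$, with boundary conditions $y^1(0)=y^2(T)=0$, has a Green's operator $G_j$ on $L^2$. For an absolute constant $C_0$,
\[
\|G_j\|\le C_0\Theta,\qquad\|G_j\|_{\HS}^2\le C_0^2\Theta^2n_j .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{The slots act as kicks.} Fix $I=[t_0,t_1]$ and drop the subscripts from $L_m,\ell_m,S_I,s_I^\pm$. On $\mathcal A$ we have $|z_i|\ge1$ and $|\rho_iz_i|^2\le6S/(|g|\ell)$. In the left slot, the deformed pair is $(\rho_iz_i\chi_i+O(L),\,O(L))$ by \eqref{selected}. The deformed coefficient matrix is therefore $-g\rho_i^2z_i^2\chi_i^2\,e_1e_2^T$ plus a remainder, whose integral over the slot is at most
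\[
C\ell\big(1+|g|L(L+|\rho_iz_i|)\big)\le C(\ell L^3+\ell^{1/2}L^2)\le Cc_0^{1/2}L^{-4}.
\]
The main term is nilpotent and $\int\chi_i^2=\ell/3$. Its propagator has norm at most $1+2S$, and across the slot it equals $\Id+s^-e_1e_2^T$. By variation of constants, the remainder changes this propagator and its inverse by at most $CS^3c_0^{1/2}L^{-4}$. The undeformed propagator is within $C\ell L^3$ of the identity in the slot. The right slot is treated in the same way, with $e_2e_1^T$. Hence, for small $c_0$,
\begin{equation}\label{kicks}
\Psi_j(t_1,t_0)=Q^+\Phi_j(t_1,t_0)Q^-,
\end{equation}
where $Q^-=\Phi_j(t_0,t_0+\ell)\Psi_j(t_0+\ell,t_0)$ and $Q^+=\Psi_j(t_1,t_1-\ell)\Phi_j(t_1-\ell,t_1)$ satisfy
\begin{equation}\label{Q}
\bigg\|(Q^-)^{\pm1}-\begin{pmatrix}1&\pm s^-\\0&1\end{pmatrix}\bigg\|\le\frac1S,\qquad
\bigg\|(Q^+)^{\pm1}-\begin{pmatrix}1&0\\\pm s^+&1\end{pmatrix}\bigg\|\le\frac1S .
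\end{equation}
Also $\|\Psi_j(t,t')\|\le10S$ for $t,t'$ in the same slot.

\emph{Proof of (a).} Let $w=(w^1,1)$ with $|w^1|\le1$. Then $Q^-w=(s^-+O(1),O(1))$. By \eqref{su11}, the matrix $\Phi_j(t_1,t_0)$ maps this to $(p_Is^-+O(|p_I|),\,O(|p_I|S))$. Applying $Q^+$ gives
\[
\Psi_j(t_1,t_0)w=\big(O(|p_I|S),\ p_Is^-s^++O(|p_I|S)\big),
\]
with absolute implied constants. For large $C_1$, the cone $\{|w^1|\le|w^2|\}$ is thus preserved, and the second component is multiplied by $p_Is^-s^+(1+\epsilon_I)$ with $|\epsilon_I|\le\frac12$. Starting from $e_2$ at time $0$ proves (a). In particular, the boundary value problem in (b) is uniquely solvable.

\emph{Proof of (b).} Let $y$ solve the deformed equation with the boundary conditions, except for a jump at a time $s$ inside a selected interval $I_0$. On each selected $I$ write $y=J\hat y$. Here $J(t)=\Psi_j(t,t_0+\ell)\Phi_j(t_0+\ell,t)$ in the left slot, $J(t)=\Psi_j(t,t_1-\ell)\Phi_j(t_1-\ell,t)$ in the right slot, and $J=\Id$ elsewhere. Then $\hat y$ solves the undeformed local equation inside $I$, apart from a jump $h$ at time $s$, and
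\[
\hat y(t_0+)=Q^-y(t_0),\qquad y(t_1)=Q^+\hat y(t_1-).
\]

Let $I'$ follow $I$, and let $w$ be the value of $y$ at their common endpoint. Let $x$ and $x'$ be the limits of $\hat y$ there from the left and from the right. Write $S=S_I$ and $S'=S_{I'}$. By \eqref{Q},
\[
S|w^1|\le|x|+2|w|,\qquad S'|w^2|\le|x'|+2|w|,
\]
so that $|w|\le2(|x|/S+|x'|/S')$. Moreover $|x^1|\le|w^1|+|w|/S$ and $|x'^2|\le|w^2|+|w|/S'$. Combining these inequalities,
\[
|x^1|\le\frac6S\Big(|x|+\frac{|x'|}{S'}\Big),\qquad|x'^2|\le\frac6{S'}\Big(|x'|+\frac{|x|}{S}\Big).
\]
At the times $0$ and $T$, the boundary conditions give the same bounds with the missing neighbour omitted.

Put $Y_I=\sup_I|\hat y|$ and $Z_I=Y_I/S_I$, and let $I^\pm$ be the intervals adjacent to $I$. Since $S_I\ge200D_I$, inequality \eqref{apriori} yields
\[
Y_I\le2D_I|h|\mathbf 1_{\{I=I_0\}}+\tfrac18(Z_{I^-}+Z_{I^+}),\qquad
Z_I\le|h|\mathbf 1_{\{I=I_0\}}+\tfrac18(Z_{I^-}+Z_{I^+}).
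\]
Let $d(I,I_0)$ be the number of steps from $I_0$ to $I$. Multiplying the second inequality by $2^{d(I,I_0)}$ and taking the maximum over $I$ gives $Z_I\le2^{1-d(I,I_0)}|h|$. Hence, for $t\in I$ and $s\in I_0$,
\[
\|G_j(t,s)\|\le\|J(t)\|\,\|J(s)^{-1}\|\big(2D_I\mathbf 1_{\{I=I_0\}}+2^{-d(I,I_0)}\big).
\]
For small $c_0$ we have $\int_I\|J^{\pm1}\|^2\le|I|+2\ell(20S_I)^2\le2|I|$. By \eqref{selected} and $\tau\le\Theta$, the block $\mathbf 1_IG_j\mathbf 1_{I_0}$ therefore has Hilbert--Schmidt norm at most an absolute constant times $\Theta\,2^{-d(I,I_0)}$. Summing over the blocks proves both bounds.
\end{proof}

\subsection{Restoring the coupling and returning to the real torus}\label{sec:return}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Put $\eta_0=1/(2C_0)$ and $n=\sum_jn_j$. For $\lambda\in[0,1]$, let $\Psi^\lambda$ be the propagator of the deformed system with coupling $\lambda\bK$. Let $\iota:\C^N\to\C^{2N}$ be the inclusion of the second components, and put
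\[
F_\lambda(z)=\det\big(\iota^T\Psi^\lambda(T,0)\iota\big).
\]
This function is holomorphic on $(\C\setminus\{0\})^{2n}$. It vanishes exactly when the homogeneous problem with $y_j^1(0)=y_j^2(T)=0$ for all $j$ has a non-zero solution.

Let $z\in\mathcal A$ and $G=\bigoplus_jG_j$. Since $\|G\bK\|\le\frac12$, the coupled problem has the Green's operator $G^\lambda=(1-\lambda G\bK)^{-1}G$. Thus $F_\lambda(z)\ne0$ and $\|G^\lambda\|_{\HS}\le2\|G\|_{\HS}$. For $t<t'$,
\[
G^\lambda(t,t')=-\Psi^\lambda(t,0)\,\iota\,\big(\iota^T\Psi^\lambda(T,0)\iota\big)^{-1}\iota^T\Psi^\lambda(T,t').
\]
Duhamel's formula therefore gives
\[
\frac{\partial_\lambda F_\lambda}{F_\lambda}=-\int_0^T\tr\big(\bK G^\lambda(t,t+)\big)\rmd t=-\lambda\int_0^T\!\!\int_0^T\tr\big(\bK G(t,t')\bK G^\lambda(t',t)\big)\rmd t'\rmd t .
\]
In the second step we used $G^\lambda=G+\lambda G\bK G^\lambda$, and the fact that $G$ is diagonal in the sites while $\bK$ has zero diagonal blocks. The last expression is bounded by $2\|\bK\|^2\|G\|_{\HS}^2\le n$. Integrating in $\lambda$ and using Lemma~\ref{lem:site}(a), we get
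\begin{equation}\label{factor}
F_1(z)=e^{\varphi(z)}\prod_Ip_Is_I^-s_I^+\quad\text{on }\mathcal A,
\end{equation}
with $\varphi$ holomorphic on $\mathcal A$ and $|\varphi|\le2n$. The product is now over all selected intervals.

For $x\in\R^{2n}$, let $\mathcal R(x)$ be the mean of $\log|F_1|$ over the torus $\{|z_i|=e^{x_i}\}$. Since $\log|F_1|$ is plurisubharmonic, $\mathcal R$ is convex \cite{Ron74}. The mean of $\varphi$ is the same on all such tori in $\mathcal A$. By \eqref{factor}, $\mathcal R$ therefore coincides on an open set with an affine function of the form $\text{const}+2\sum_ix_i$. A convex function lies above every affine function with which it agrees on an open set. Evaluating at $x=0$ gives
\begin{equation}\label{ronkin}
\mathcal R(0)\ge\sum_I\log|p_I|+\sum_i\log\Big(\tfrac13|g|\,\ell_{m(i)}\rho_i^2\Big)-2n ,
\end{equation}
where $m(i)$ is the level of the slot $i$.

On the real torus, $F_1$ is an $N\times N$ minor of $\Phi(T,0)$ along the corresponding path. By Lemma~\ref{lem:tori},
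\[
\mathcal R(0)\le\E\big[\log\|\wedge^N\Phi(T,0)\|\,\big|\,\mathcal T\big].
\]
By \eqref{su11} and submultiplicativity, the sum of $\log|p_I|$ over a cell is at least the logarithm of the norm of $\Phi_j$ across that cell, minus $M_\cc\log2$. Also $|g|\ge a$ and $\log(1/\ell_{m_\cc})\le C\log(BM_\cc)$. Taking expectations in \eqref{ronkin}, and using \eqref{radii} and stationarity, we obtain
\[
\E\log\|\wedge^N\Phi(T,0)\|\ge\frac T\tau\sum_j\E\Big[\log\|\Phi_j(\tau,0)\|-CM_j\log(BM_j)\Big].
\]
Divide by $T$ and apply \eqref{kingman}.
\end{proof}

\subsection{The upper bound}\label{sec:upper}

Let $P(u)\ge\Id$ be a symmetric operator on $\C=\R^2$, depending continuously on $u\in\C$ with at most polynomial growth. Regard $\Phi_j$ as a real $2\times2$ matrix and put
\[
\tP_j(t,s)=P(u_j(t))\,\Phi_j(t,s)\,P(u_j(s))^{-1}.
\]

\begin{proposition}\label{prop:upper}
Let $l_{j,1}\ge l_{j,2}$ be the logarithms of the singular values of $\tP_j(\tau,0)$. For all $k$ and all $s\in\R$,
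\begin{align*}
\Sigma_k-ks\le{}&\frac1\tau\sum_j\E\big[(l_{j,1}-s\tau)^++(l_{j,2}-s\tau)^+\big]\\
&+2\kappa\sum_j\sum_{j'\sim j}\sup_{t\le\tau}\E\big[\|\tP_j(t,0)^{-1}\|\,\|P(u_j(t))\|\,\|\tP_{j'}(t,0)\|\big].
\end{align*}
\end{proposition}

\begin{proof}
Conjugation by $\bigoplus_jP(u_j(t))$ does not change the exponents, so \eqref{kingman} also holds for the conjugated cocycle. This cocycle equals $(\bigoplus_j\tP_j(t,0))\,\Xi(t)$. Here $\Xi(0)=\Id$, and $\Xi$ solves a linear equation whose coefficient matrix has the blocks
\[
\tP_j(t,0)^{-1}P(u_j(t))K_{jj'}P(u_{j'}(t))^{-1}\tP_{j'}(t,0).
\]
The quantity $\log\|\wedge^k\Xi(\tau)\|$ is at most the time integral of the trace norm of this matrix. This gives the second term. The first term comes from bounding the sum of the $k$ largest numbers $l_{j,m}-s\tau$ by the sum of all their positive parts.
\end{proof}

\section{Large shear}\label{sec:shear}

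We now prove Theorem~\ref{thm:shear}. We first estimate the local propagator on the time scale $t_b=b^{-2/3}$, then control $M_j$, and finally combine the two finite-time bounds. Throughout, $b$ is large, all estimates are uniform over networks and sites, and constants may depend on $\kappa$.

\subsection{Growth of the local propagator}

We use the weight $P$ defined by
\[
|P(u)v|^2=|v|^2+b^{2/3}(\Re\bar uv)^2,\qquad\|P(u)\|=\det P(u)=(1+b^{2/3}|u|^2)^{1/2}.
\]
Fix a site $j$. Write $r_t=|u_j(t)|$ and $R_t=1+\max_{k\simeq j}|u_k(t)|$. Let $v_t=\Phi_j(t,0)v_0$, where $v_0\ne0$ is a function of $u(0)$, and put $V_t=|P(u_j(t))v_t|$. For $w=\bar u_jv$, a direct computation gives
\begin{align}
\rmd w&=\big(2\alpha_jw-2ar^2w-2gr^2\Re w+\overline{(Ku)_j}\,v\big)\rmd t+\sigma v\,\rmd\bar W_j,\label{weq}\\
\tfrac{\rmd}{\rmd t}|v|^2&=4b\,\Re w\,\Im w+O(R^2|v|^2).\label{veq}
\end{align}

\begin{lemma}\label{lem:crude}
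For $n,p\ge1$ and $nt_b\le1$, we have $\E\sup_{t\le nt_b}\|\tP_j(t,0)^{\pm1}\|^p\le C_{n,p}$.
\end{lemma}

\begin{proof}
The real part of \eqref{weq} does not contain $b$. Using $2b^{1/3}|\Re w||v|\le V^2$, we see from \eqref{weq} and \eqref{veq} that $\log V_t$ has drift $O(b^{2/3}R_t^2)$. Its quadratic variation grows at rate $O(b^{2/3})$. The same bounds hold for $\log(1+b^{2/3}r_t^2)$, and hence for $\log\det\tP_j(t,0)$. By Lemma~\ref{lem:moments} and the exponential martingale inequality, the increments of these processes on $[0,nt_b]$ have bounded exponential moments of all orders. Apply this to two initial vectors for which the $P(u_j(0))v_0$ are orthonormal, and use $\|\tP_j^{-1}\|=\|\tP_j\|/\det\tP_j$.
\end{proof}

Let $\varepsilon\le1/100$ be a small absolute constant, to be fixed below, and let $\tau_0=t_b(\log b)^2$. Let $\mathfrak t$ be the first time at which $R_t>\log b$ or $|r_t-r_0|>b^{-1/4}$, capped at $2\tau_0$. We set $\mathfrak t=0$ if $r_0<b^{-\varepsilon}$. The good event is $\G=\{\mathfrak t=2\tau_0\}$. The equation for $r_t^2$ does not contain $b$, so Lemma~\ref{lem:moments} and the exponential martingale inequality give
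\begin{equation}\label{good}
\P(\G^c)\le Cb^{-\varepsilon}.
\end{equation}

Following \cite{PW88,Bax}, we rescale:
\[
\omega=(2\sigma br_0)^{2/3},\qquad \nu=(2br_0^4/\sigma^2)^{1/3},\qquad \mathbf y=(X,Y)=(\nu\Re w,\,\Im w).
\]
Thus $2br_0^2/\nu=\omega$ and $\nu\sigma/r_0=\omega^{1/2}$. The noise term in \eqref{weq} is $(\sigma/r)w\,(\rmd B_2-\rmi\,\rmd B_1)$, where $B_2-\rmi B_1=\int(u_j/r)\,\rmd\bar W_j$ defines two independent Brownian motions. Before time $\mathfrak t$ we therefore have
\begin{equation}\label{reduced}
\rmd\mathbf y=\omega(e_2e_1^T+E_0)\mathbf y\,\rmd t+\omega^{1/2}(e_1e_2^T+E_1)\mathbf y\,\rmd B_1+\omega^{1/2}E_2\mathbf y\,\rmd B_2,\qquad\|E_i\|\le b^{-1/5}.
\end{equation}
Indeed, the errors are of order $|r/r_0-1|$, $\nu(R^2+R/r)/\omega$ and $\sigma/(r\omega^{1/2})$. Each of these is $O(b^{-1/4+\varepsilon})$. Since $r^2V^2=(\Im w)^2+(1+b^{2/3}r^2)(\Re w)^2$, we also have, before $\mathfrak t$,
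\begin{equation}\label{compare}
\big|\log(r_0V_t/|\mathbf y_t|)\big|\le C+|\log r_0| .
\end{equation}

\begin{lemma}\label{lem:growth}
The following estimates hold for large $b$.
\begin{enumerate}
\item[(a)] For every $\delta>0$, all $b\ge b_0(\delta)$ and $t\le2\tau_0$,
\[
\E\big[\mathbf 1_\G\,|\log(V_t/V_0)-\gamma_0\omega t|\big]\le\delta t/t_b+C_\delta .
\]
\item[(b)] For each $s\le2\tau_0$, $\ \P\big(\G\cap\{\inf_{s\le t\le2\tau_0}V_t<b^{-4\varepsilon}V_s\}\big)\le b^{-c}$.
\item[(c)] $\tau_0^{-1}\int_{\tau_0}^{2\tau_0}\P\big(\G\cap\{|Y_t|\le b^{-\varepsilon}|X_t|\}\big)\rmd t\le Cb^{-\varepsilon/3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal L_0$ be the generator of \eqref{nilpotent}, and let $\mathbf y^0_t$ be its solution starting from $\mathbf y$. The induced diffusion on the projective line is non-degenerate except at $Y=0$, where its drift does not vanish. It has a unique stationary measure \cite{PW88,AX90}. Hence $T^{-1}\E\log(|\mathbf y_T^0|/|\mathbf y|)\to\gamma_0$, uniformly in $\mathbf y\ne0$. For large $T=T(\delta)$, the function
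\[
\Upsilon(\mathbf y)=\frac1T\int_0^T\E\log|\mathbf y^0_t|\,\rmd t
\]
thus satisfies $|\mathcal L_0\Upsilon-\gamma_0|\le\delta$. Moreover, $\Upsilon-\log|\cdot|$ is smooth and homogeneous of degree zero. By \eqref{reduced}, before time $\mathfrak t$ and for $b\ge b_0(\delta)$, the process $\Upsilon(\mathbf y_t)$ has drift within $2\delta\omega$ of $\gamma_0\omega$. Its quadratic variation grows at rate at most $C_\delta\omega$.

Part (a) follows, after renaming $\delta$, from \eqref{compare} and the bounds $\E\omega\le C/t_b$ and $\E|\log r_0|\le C$ given by Lemma~\ref{lem:moments}.

For (b), take $\delta=\gamma_0/4$. Then $\exp(-\theta\Upsilon(\mathbf y_{t\wedge\mathfrak t}))$ is a supermartingale for an absolute $\theta>0$. By \eqref{compare}, the event in (b) forces $\Upsilon$ to drop by at least $\varepsilon\log b$ after time $s$. This has probability at most $b^{-\theta\varepsilon}$.

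For (c), let $x=Y/X$ and $\epsilon=b^{-\varepsilon}$. On functions of $x$ we have $\mathcal L_0=(1+x^3)\partial_x+\frac12x^4\partial_x^2$. Let $\phi_1$ be smooth, odd and non-decreasing, with $\phi_1'=1$ on $[-1,1]$ and $\phi_1'=0$ outside $[-2,2]$. Let $\phi(x)$ be $\epsilon\phi_1(x/\epsilon)$ times a fixed cut-off which equals one on $[-\frac12,\frac12]$ and vanishes outside $[-1,1]$. Then
\[
|\phi|\le C\epsilon,\qquad\|\phi\|_{C^2}\le C/\epsilon,\qquad\mathcal L_0\phi\ge\tfrac12\mathbf 1_{\{|x|\le\epsilon\}}-C\epsilon .
\]
It\^o's formula for \eqref{reduced} gives
\[
\E\Big[\omega\int_0^{\mathfrak t}\mathbf 1_{\{|x_t|\le\epsilon\}}\rmd t\,\Big|\,u(0)\Big]\le C\epsilon+C\omega\tau_0\big(\epsilon+b^{-1/5}/\epsilon\big).
\]
Divide by $\omega\tau_0$, which is at least $c\,b^{-2\varepsilon/3}$ when $\mathfrak t>0$.
\end{proof}

\subsection{The number of intervals}

We take $\Theta=\eta_0/(\Delta\kappa)$. For $\tau\in[\tau_0,2\tau_0]$ we then have $\tau\le\Theta$ and $\log B\le C\log b$.

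\begin{lemma}\label{lem:M}
For every network there is $\tau\in[\tau_0,2\tau_0]$ with $\sum_j\E[M_j\log(BM_j)]\le CN\log b$.
\end{lemma}

\begin{proof}
Let $Z$ be the supremum of $\|\tP_j(t,nt_b)^{\pm1}\|$ over integers $0\le n\le2(\log b)^2$ and $t\in[nt_b,(n+1)t_b]$. By Lemma~\ref{lem:crude} and stationarity, $\P(Z>b^\theta)$ decays faster than any power of $b$, for each $\theta>0$.

\emph{Step 1: usually $M_j=1$.} Take $v_0=u_j(0)$. Let $0=t_0<\dots<t_{n_*}=\tau$ consist of $\tau$ and the multiples of $t_b$ below it, and abbreviate $V_n=V_{t_n}$. Suppose that $\G$ holds, that $Z\le b^\varepsilon$, that $|Y_\tau|>b^{-\varepsilon}|X_\tau|$, and that
\begin{equation}\label{nodrop}
V_{n'}\ge b^{-4\varepsilon}V_n\quad\text{for all }n\le n'.
\end{equation}
On $\G$, both $\det\Phi_j(t,s)$ and $\det\tP_j(t,s)$ are at most $C$ for $s\le t\le\tau$.

At time $t_n$, choose a positively oriented orthonormal frame whose first vector is parallel to $P(u_j(t_n))v_{t_n}$. In these frames $\tP_j(t_{n'},t_n)$ is upper triangular. Its diagonal entries are $V_{n'}/V_n$ and $\det\tP_j(t_{n'},t_n)V_n/V_{n'}$. Multiplying the one-step matrices, we see that its off-diagonal entry is bounded by
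\[
CZ\sum_{n<k\le n'}\frac{V_{n'}}{V_k}\,\frac{V_n}{V_{k-1}} .
\]
By \eqref{nodrop}, it follows that $\|\tP_j(t_{n'},t_n)\|\le b^{O(\varepsilon)}V_{n'}/V_n$. Here and below, the constants in $O(\varepsilon)$ are absolute.

Rounding a time down to the grid costs a factor $Z$. Also $\|\Phi_j(t,s)\|\le\|P(u_j(s))\|\,\|\tP_j(t,s)\|$. Using \eqref{nodrop} once more, we get
\[
\|\Phi_j(\tau,t)\|\,\|\Phi_j(s,0)\|\le b^{2/3+O(\varepsilon)}\,V_\tau/V_0\qquad(0\le s\le t\le\tau).
\]
On the other hand, $|v_0|=V_0/\|P(u_j(0))\|\le b^{-1/3+\varepsilon}V_0$. By \eqref{compare}, $|v_\tau|\ge|Y_\tau|/r_\tau\ge b^{-O(\varepsilon)}V_\tau$. Hence
\[
\|\Phi_j(\tau,0)\|\ge b^{1/3-O(\varepsilon)}\,V_\tau/V_0 ,
\]
and \eqref{Dbound} gives $\hat D_{[0,\tau]}\le b^{1/3+O(\varepsilon)}$. We fix $\varepsilon$ so that this is at most $b^{1/2}$. Then $\tau\hat D_{[0,\tau]}\le\Theta$, that is, $M_j=1$.

By \eqref{good} and Lemma~\ref{lem:growth}(b),(c), the average of $\P(M_j>1)$ over $\tau\in[\tau_0,2\tau_0]$ is at most $Cb^{-2c_1}$ for some $c_1>0$. We choose $\tau$ such that
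\begin{equation}\label{M1}
\sum_j\P(M_j>1)\le CNb^{-2c_1}.
\end{equation}

\emph{Step 2: $M_j$ is almost never large.} Suppose that $Z\le b^{c_1/10}$ and $R_t\le\log b$ on $[0,2\tau_0]$. This fails with probability smaller than any power of $b$. For $0\le t-s\le t_b$ we then have $\|\Phi_j(t,s)\|\le2b^{1/3}Z^3\log b$ and $\frac12\le\det\Phi_j(t,s)\le2$. By \eqref{Dbound}, every interval with $|I|\le t_bb^{-c_1}$ satisfies
\[
|I|\hat D_I\le Cb^{-c_1}Z^6(\log b)^2\le\Theta .
\]
Thus $M_j\le4b^{c_1}(\log b)^2$.

Finally, the last bound in \eqref{Dbound} shows that $M_j\le Cb\sup_{t\le1}R_t^2$ always holds. Combining these two estimates with \eqref{M1} and Lemma~\ref{lem:moments} proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:shear}}

Put $\gamma_j=\gamma_0(2\sigma|u_j(0)|)^{2/3}$, so that $\gamma_0\omega=b^{2/3}\gamma_j$. We write $o(N)$ for $N$ times a quantity tending to zero as $b\to\infty$, uniformly over networks.

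\emph{Lower bound.} Take $\tau$ from Lemma~\ref{lem:M}. On $\G$ we have $\log\|\Phi_j(\tau,0)\|\ge\log(V_\tau/V_0)-C\log b$. In all cases,
\[
\log\|\Phi_j(\tau,0)\|\ge\tfrac12\log\det\Phi_j(\tau,0)\ge-C\tau\sup_{t\le1}R_t^2 .
\]
Since $\tau/t_b\ge(\log b)^2$, terms of order $\log b$ are negligible. Proposition~\ref{prop:lower}, Lemma~\ref{lem:growth}(a), Lemma~\ref{lem:M} and \eqref{good} give
\begin{equation}\label{lowerfinal}
b^{-2/3}\Sigma_N\ge\sum_j\E\gamma_j-o(N).
\end{equation}

\emph{Upper bound.} Apply Proposition~\ref{prop:upper} with $\tau=nt_b$ for a fixed integer $n$, and with $sb^{2/3}$ in place of $s$. By Lemma~\ref{lem:crude}, the coupling term is at most $C_nNb^{1/3}$. On $\G$, the number $l_{j,1}+l_{j,2}=\log\det\tP_j(\tau,0)$ tends to zero. By Lemma~\ref{lem:crude} and \eqref{good}, it therefore tends to zero in $L^1$. Lemma~\ref{lem:growth}(a), applied to two initial vectors as in Lemma~\ref{lem:crude}, gives
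\[
\E(l_{j,1}-n\gamma_j)^+\le2\delta n+C_\delta+o(1).
\]
The function $x\mapsto(x-sn)^++(-x-sn)^+$ is even, $1$-Lipschitz and non-decreasing on $x\ge0$. Letting first $b\to\infty$, then $n\to\infty$ and then $\delta\to0$, we conclude that
\begin{equation}\label{upperfinal}
b^{-2/3}\Sigma_k\le ks+\sum_j\E\big[(\gamma_j-s)^++(-\gamma_j-s)^+\big]+o(N),
\end{equation}
uniformly in $k$ and $s$.

\emph{Conclusion.} Since $H=\max_{0\le k\le2N}\Sigma_k$, inequality \eqref{lowerfinal} and inequality \eqref{upperfinal} with $s=0$ show that
\[
b^{-2/3}H=\sum_j\E\gamma_j+o(N).
\]
By Lemmas~\ref{lem:moments} and~\ref{lem:amplitude}, $\E|u_j|^{2/3}-\int r^{2/3}\nu_{\alpha_j}(\rmd r)\to0$ uniformly. This proves (ii).

For (i), use Lemma~\ref{lem:moments} to choose $s>0$ with $\P(\gamma_j<s)\le\delta/2$. Applying \eqref{upperfinal} with $s$ and with $-s$ gives
\[
b^{-2/3}\Sigma_k\le\sum_j\E\gamma_j+s\min(k,2N-k)-\sum_j\E\min(\gamma_j,s)+o(N).
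\]
By \eqref{lowerfinal}, for large $b$ and $|k-N|\ge\delta N$,
\[
b^{-2/3}(\Sigma_k-\Sigma_N)\le-s|k-N|+\tfrac12s\delta N+o(N)\le-\tfrac14s|k-N| .
\]
For $k<N$ we have $\Sigma_N-\Sigma_k\le(N-k)\Lambda_{k+1}$. For $k>N$ we have $\Sigma_k-\Sigma_N\ge(k-N)\Lambda_k$. Thus (i) holds with $c=s/4$. \qed

\section{Weak coupling}\label{sec:weak}

We prove Theorem~\ref{thm:weak}. Here $b$ is fixed, constants may depend on it, and $o(N)$ refers to the limit $\kappa\to0$. Let $u^0$ be the stationary single oscillator, and let $\Phi^0$ be its propagator. With $\alpha=\Re\mu$, integrating the derivative of the density of $|u^0|^2$ shows that $a\,\E|u^0|^2>\alpha$. By \eqref{trace}, it follows that $\Lambda_1^0+\Lambda_2^0<0$.

The stationary law of \eqref{sde} is invariant under a common rotation of all sites. By Lemma~\ref{lem:amplitude}, the law of $u_j(0)$ therefore converges to that of $u^0(0)$ as $\kappa\to0$. The additional force $(\mu_j-\mu)u_j+(Ku)_j$ tends to zero in $L^1$. The solution of the single oscillator equation depends continuously on its initial value and on its driving path. Hence, for each $\tau$, the law of $u_j$ on $[0,\tau]$ converges to that of $u^0$, uniformly over networks and sites. By Lemma~\ref{lem:moments}, all moments of $\sup_{t\le\tau}\|\Phi_j(t,0)^{\pm1}\|$ stay bounded.

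Apply Proposition~\ref{prop:upper} with $P=\Id$. Letting first $\kappa\to0$ and then $\tau\to\infty$, we obtain, for each $s$,
\begin{equation}\label{weakupper}
\sum_i(\Lambda_i-s)^+\le N(\Lambda_1^0-s)^++N(\Lambda_2^0-s)^++o(N).
\end{equation}
With $s=0$, this proves the theorem when $\Lambda_1^0\le0$.

Assume now that $\Lambda_1^0>0$. We use the subadditive ergodic theorem, forwards and backwards in time, and Birkhoff's theorem. They show that, uniformly in $0\le s\le t\le\tau$ and up to errors which are $o(\tau)$ in probability,
\begin{gather*}
\log\|\Phi^0(s,0)\|=\Lambda_1^0s,\qquad\log\|\Phi^0(\tau,t)\|=\Lambda_1^0(\tau-t),\\
\log\det\Phi^0(t,s)=(\Lambda_1^0+\Lambda_2^0)(t-s).
\end{gather*}
By \eqref{Dbound}, it follows that $\tau^{-1}\log\hat D_{[0,\tau]}(u^0)\to0$ in probability.

Fix $\delta>0$ and put $\Theta=\tau e^{\delta\tau}$, so that $\log B=\delta\tau+O(\log\tau)$. Since $\hat D_{[0,\tau]}$ is a continuous function of the path,
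\begin{equation}\label{weakM}
\lim_{\tau\to\infty}\limsup_{\kappa\to0}\ \sup\,\P(M_j>1)=0,
\end{equation}
where the supremum is over networks and sites. Moreover, $\E(\int_I\|A_j\|)^4\le C|I|^4$. By \eqref{Dbound} and Markov's inequality, for large $\tau$,
\[
\P(M_j>2^m)\le C\,2^m\Big(\frac{2^{-m}\tau}{\delta\tau}\Big)^4+\frac{C\tau}{(2^me^{\delta\tau})^4}\le C_\delta2^{-3m}.
\]
The Cauchy--Schwarz inequality now gives
\[
\E[M_j\log(BM_j)]\le\big(1+C_\delta\,\P(M_j>1)^{1/2}\big)\log B .
\]
Proposition~\ref{prop:lower} applies once $\kappa\le\eta_0/(\Delta\Theta)$, and $\E\log\|\Phi^0(\tau,0)\|\ge\tau\Lambda_1^0$ by \eqref{kingman}. Letting $\kappa\to0$, then $\tau\to\infty$ and then $\delta\to0$, and using \eqref{weakM}, we find
\begin{equation}\label{weaklower}
\Sigma_N\ge N\Lambda_1^0-o(N).
\end{equation}

Together with \eqref{weakupper} for $s=\Lambda_1^0$, this yields $\sum_{i\le N}|\Lambda_i-\Lambda_1^0|=o(N)$. Next, \eqref{weaklower} and \eqref{weakupper} for $s=\Lambda_2^0$ give $\sum_{i>N}(\Lambda_i-\Lambda_2^0)^+=o(N)$. By \eqref{trace} we also have $\sum_{i>N}(\Lambda_i-\Lambda_2^0)=o(N)$. Hence $\sum_{i>N}|\Lambda_i-\Lambda_2^0|=o(N)$. Since $\Lambda_2^0<0$, the statement about $H$ follows. \qed

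\appendix
\section*{Appendix}

\section{Estimates for the stationary measure}\label{app:stat}

Let $\mathcal L$ be the generator of \eqref{sde} and put $x_j=|u_j|^2$. For a smooth function $\psi$,
\begin{equation}\label{gen}
\mathcal L\psi(x_j)=\big(2\alpha_jx_j-2ax_j^2+2\sigma^2+2\Re(\bar u_j(Ku)_j)\big)\psi'(x_j)+2\sigma^2x_j\psi''(x_j).
\end{equation}
This expression does not contain $b$.

\begin{proof}[Proof of Lemma~\ref{lem:moments}]
Let $\psi_j=e^{\theta x_j}$. Since $\psi_j|u_j||u_k|\le x_j\psi_j+x_k\psi_k$, formula \eqref{gen} gives
\[
\mathcal L\psi_j\le C_\theta-a\theta x_j^2\psi_j+\frac{a\theta}{2\Delta}\sum_{k\sim j}x_k^2\psi_k .
\]
Summing over $j$ shows that $\sum_j\psi_j$ is a Lyapunov function, and that the numbers $m_j=\E x_j^2\psi_j$ are finite. As this holds for all $\theta$, stationarity gives $\E\mathcal L\psi_j=0$. Thus $a\theta m_j\le C_\theta+\frac12a\theta\max_km_k$, and $\max_jm_j\le C_\theta$. The bound on the supremum over $[0,1]$ follows from It\^o's formula for $\psi_j$ and Doob's inequality.

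Next take $\psi(x)=\log(x+\epsilon^2)$ with $\epsilon\le1$. The terms of \eqref{gen} containing $\sigma$ add up to $2\sigma^2\epsilon^2/(x_j+\epsilon^2)^2$. This is at least $\sigma^2/(2\epsilon^2)$ when $|u_j|\le\epsilon$. The other terms are $O(1/\epsilon)$ in $L^1$. Stationarity gives $\P(|u_j|\le\epsilon)\le C\epsilon$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:amplitude}]
Let $\psi'$ be smooth with compact support in $(0,\infty)$. We claim that the coupling term in \eqref{gen} has expectation tending to zero. This is clear if $\kappa\to0$.

Suppose that $b\to\infty$. Fix $k\sim j$ and $\epsilon>0$, and put $d=x_k-x_j$. The part of $\mathcal L$ containing $b$ annihilates functions of the $x_l$, and it multiplies $\bar u_ju_k$ by $\rmi bd$. Stationarity for the function $\psi'(x_j)\bar u_ju_k\,d/(d^2+\epsilon^2)$ therefore gives
\[
\bigg|\E\Big[\psi'(x_j)\bar u_ju_k\frac{d^2}{d^2+\epsilon^2}\Big]\bigg|\le\frac{C_{\psi,\epsilon}}b .
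\]
Now take a function of $d$ with derivative $\epsilon\arctan(d/\epsilon)$. The quadratic variation of $d$ grows at rate $4\sigma^2(x_j+x_k)$, so stationarity gives
\[
\E\Big[(x_j+x_k)\frac{\epsilon^2}{d^2+\epsilon^2}\Big]\le C\epsilon .
\]
These two bounds prove the claim.

By Lemma~\ref{lem:moments}, the laws of $x_j$ are tight, and any limit $\pi$ has no atom at zero. By the claim and \eqref{gen}, $(2\sigma^2x\pi)'=(2\alpha x-2ax^2+2\sigma^2)\pi$ on $(0,\infty)$ in the sense of distributions. Thus $\pi$ has density proportional to $\exp((\alpha x-ax^2/2)/\sigma^2)$, which corresponds to $\nu_\alpha$.
\end{proof}

\section{Squares as mixtures of circles}

\begin{lemma}\label{lem:square}
Let $\zeta$ be uniform on a square of side $s$ in $\C$. There are measurable functions $\zeta^0$ and $\rho\le s$ of $\zeta$ such that, given $(\zeta^0,\rho)$, the point $\zeta$ is uniform on the circle with centre $\zeta^0$ and radius $\rho$. Moreover, $\E\log(s/\rho)$ is bounded by an absolute constant.
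\end{lemma}

\begin{proof}
Take $s=1$ and remove the inscribed disc. Up to a null set, the rest is a disjoint union of maximal dyadic squares. Those of side $2^{-n}$ have total area $O(2^{-n})$. Repeat the construction in each of these squares. The point $\zeta$ falls into a disc after a geometrically distributed number of steps, and each step lowers the logarithm of the side by an amount with finite mean. The logarithm of the radius of this disc is therefore integrable. Let $\zeta^0$ be the centre of the disc and put $\rho=|\zeta-\zeta^0|$. Given the disc, $\zeta$ is uniform on it, and the claims follow.
\end{proof}

\end{document}
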